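\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}^{2}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^{2}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Gr}{\mathrm{Gr}^{+}}
\newcommand{\Res}{\mathcal{R}}
\newcommand{\del}{\partial}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\rank}{rank}

\title[Mapping class groups of 4-manifolds and residual finiteness]{Mapping class groups of simply-connected 4-manifolds need not be residually finite}
\author{Claude}
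\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the smooth mapping class group of $2\CP \# n\CPb$ is not residually finite for any $n \geq 11$.
In fact, the intersection of its finite-index subgroups surjects onto a free abelian group of infinite rank, whereas this intersection is finite for closed simply-connected manifolds of dimension at least $6$.
As an application, we obtain an exotic diffeomorphism of infinite order which acts trivially in every finite-dimensional representation of the mapping class group.
The proof embeds a central extension of an arithmetic group, of the type studied by Deligne, into the mapping class group.
The homomorphism comes from the period map of the singularity $x^{3}+y^{2}+z^{7}$, and its injectivity comes from a divisibility of Euler classes imposed by the families Bauer--Furuta invariant.
\end{abstract}

\maketitle

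\tableofcontents

\section{Introduction}
\label{section: Introduction}

This paper answers in the negative the question whether the smooth mapping class group
\[
\pi_{0}(\Diff(X))
\]
of a closed simply-connected $4$-manifold $X$ is always residually finite.
For a group $G$, we write $\Res(G)$ for the intersection of all subgroups of finite index, so that $G$ is residually finite exactly when $\Res(G)=1$.
We shall see that $\Res(\pi_{0}(\Diff(X)))$ can be infinitely generated, even when $X$ is a connected sum of projective planes with its standard smooth structure.
It will also follow that $\pi_{0}(\Diff(X))$ need not be linear over any field.

We first review what is known about this question.
Mapping class groups are residually finite for closed orientable surfaces, by Grossman~\cite{Gr74}, and for closed orientable irreducible $3$-manifolds, by Antol\'in--Minasyan--Sisto~\cite{AMS16}.
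For a closed simply-connected manifold of dimension at least $6$, Sullivan~\cite{Su77} proved that the mapping class group is arithmetic up to finite index and finite kernels, and so $\Res$ is a finite group.
Krannich and Randal-Williams~\cite{KRW20} found that this finite group can be non-trivial.

In dimension $4$, the topological mapping class group of a closed simply-connected manifold is residually finite.
Indeed, its orientation-preserving part is the automorphism group of the intersection form \cite{Fr82,Pe86,Qu86,GGHKP}.
The smooth mapping class group is much less understood.
Ruberman~\cite{Ru98} showed that it can contain exotic diffeomorphisms, that is, non-trivial elements which are topologically trivial, and Kang--Park--Taniguchi~\cite{KPT26} recently detected such elements for $S^{4}$ and the $K3$ surface.
Baraglia~\cite{Ba23} and Konno~\cite{Ko24} showed that it need not be finitely generated.
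See \cite{Ko26} for a survey.
These results say nothing against residual finiteness or linearity, and to our knowledge both properties have remained undecided.

Our argument has two sources.
One is the method of Konno and Taniguchi~\cite{KT22}, which extends work of Baraglia~\cite{Ba21} to $4$-manifolds with boundary.
They restrict the families Bauer--Furuta invariant to its fixed-point set, obtain a divisibility of Euler classes, and deduce that certain relations among homeomorphisms cannot hold among diffeomorphisms.
The other is a theorem of Deligne~\cite{De78} on central extensions of arithmetic groups.
The idea of applying it to mapping class groups is due to Krannich and Randal-Williams~\cite{KRW20}.
The two meet when $b^{+}(X)=2$: the Euler class which gauge theory forces to vanish is then the class of Deligne's extension.

We need some notation for the main theorem.
Let $M$ be the compact Milnor fiber of $x^{3}+y^{2}+z^{7}$, with its complex orientation.
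Its boundary is the Brieskorn sphere $\Sigma(2,3,7)$, and its intersection form is the even unimodular lattice
\[
L = U \oplus U \oplus (-E_{8})
\]
of signature $(2,10)$, where $U$ is the hyperbolic plane.
Let $\Gamma$ be the group of isometries of $L$ which preserve the orientations of positive-definite planes in $L \otimes \R$.
The Euler class of the tautological bundle of such planes defines a central extension
\[
1 \to \Z \to \wt{\Gamma} \to \Gamma \to 1,
\]
which is described in Subsection~\ref{subsection: extension}.
We denote by $\zeta$ the generator of the subgroup $\Z$.

\begin{theo}
\label{theo: main}
Let $X$ be a closed, oriented, simply-connected smooth $4$-manifold with $b^{+}(X)=2$.
Suppose that $M$ admits an orientation-preserving smooth embedding into $X$.
Then there is an injective homomorphism
\[
\rho_{X} : \wt{\Gamma} \to \pi_{0}(\Diff(X)).
\]
The element $\tau = \rho_{X}(\zeta)$ acts trivially on homology and has infinite order, and $\tau^{2}$ belongs to every finite-index subgroup of $\pi_{0}(\Diff(X))$.
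\end{theo}

Up to inversion, $\tau$ is the Dehn twist along $\del M$ defined by the Seifert circle action; see Remark~\ref{rem: Dehn twist}.

The hypothesis of Theorem~\ref{theo: main} holds for the standard manifolds
\[
X_{n} = 2\CP \# n\CPb, \qquad n \geq 11.
\]
For them we can say more:

\begin{theo}
\label{theo: standard}
For every $n \geq 11$, the group $\pi_{0}(\Diff(X_{n}))$ is not residually finite.
Moreover, there is a surjective homomorphism
\[
\Res(\pi_{0}(\Diff(X_{n}))) \to \bigoplus_{i=1}^{\infty} \Z.
\]
\end{theo}

This yields the following differences between the smooth and the topological mapping class groups.

\begin{cor}
\label{cor: comparison}
Let $n \geq 11$.
\begin{enumerate}
\item There is an exotic diffeomorphism of $X_{n}$ of infinite order in $\pi_{0}(\Diff(X_{n}))$ which is killed by every homomorphism $\pi_{0}(\Diff(X_{n})) \to GL(d,K)$, for every $d$ and every field $K$.
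In particular $\pi_{0}(\Diff(X_{n}))$ is not linear, although $\pi_{0}(\Homeo(X_{n}))$ is linear over $\Z$.
\item The surjection $\pi_{0}(\Diff(X_{n})) \to \pi_{0}(\Homeo(X_{n}))$ does not split over any subgroup of finite index.
\end{enumerate}
\end{cor}

\begin{rem}
The closest earlier results are as follows.
Baraglia~\cite{Ba23} proved that the surjection in Corollary~\ref{cor: comparison}~(2) does not split over the whole group, for the same range of $n$.
The Dehn twist along $\Sigma(2,3,7)$ was studied by Konno--Mallick--Taniguchi~\cite{KMT23} and by Konno--Lin--Mukherjee--Mu\~noz-Ech\'aniz~\cite{KLMM24}, and it is known from their work to have infinite order as a diffeomorphism of $M$ relative to the boundary.
Baraglia and Konno~\cite{BK23} used the Torelli theorem to lift an arithmetic group to the mapping class group of the $K3$ surface, and our construction of $\rho_{X}$ is a relative analog of theirs.
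The new point in Theorem~\ref{theo: main} is that the Dehn twist is the central element of an embedded copy of $\wt{\Gamma}$, which is what makes its square invisible in finite quotients.
\end{rem}

\begin{rem}
The condition $b^{+}(X)=2$ is essential to the method.
We do not decide residual finiteness for other manifolds, such as $S^{4}$ or the $K3$ surface.
\end{rem}

The paper is organized as follows.
Section~\ref{section: Preliminaries} collects the three known results that we use: Deligne's theorem, the period map for $M$, and the constraint on the Euler class of a smooth family.
In Section~\ref{section: Proof} we construct $\rho_{X}$ and prove Theorem~\ref{theo: main}.
In Section~\ref{section: Applications} we embed $M$ into $X_{11}$ and prove Theorem~\ref{theo: standard} and Corollary~\ref{cor: comparison}.
The appendix derives the statement on the period map, in the form we need, from the theory of $K3$ surfaces.

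\section{Preliminaries}
\label{section: Preliminaries}

Throughout, a diffeomorphism $f$ acts on cohomology, metrics and forms by $f_{\ast}=(f^{-1})^{\ast}$.
Loops are composed in the order which makes monodromy a homomorphism.

\subsection{The central extension and Deligne's theorem}
\label{subsection: extension}

Let $V$ be a lattice of signature $(2,q)$.
The space $\Gr(V)$ of positive-definite planes in $V \otimes \R$ is contractible.
We fix an orientation of its tautological plane bundle, and let $\Gamma(V)$ be the group of isometries of $V$ preserving this orientation.
Set
\[
\Omega(V) = \{ (P,v) \mid P \in \Gr(V),\ v \in P \setminus \{0\} \}.
\]
Let $J$ denote the rotation of $P$ by $\pi/2$.
The map $(P,v) \mapsto v+iJv$ identifies $\Omega(V)$ with one of the two components of the complex manifold
\begin{align}
\label{eq: cone}
\{ \omega \in V \otimes \C \mid \omega \cdot \omega = 0,\ \omega \cdot \bar{\omega} > 0 \}.
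\end{align}
The space $\Omega(V)$ is homotopy equivalent to a circle, and $\pi_{1}(\Omega(V))$ is generated by the class $\zeta$ of a loop $t \mapsto e^{it}\omega$.
The group $\Gamma(V)$ acts on $\Omega(V)$ and fixes $\zeta$.

Let $\wt{\Gamma}(V)$ be the group of pairs consisting of an element of $\Gamma(V)$ and a lift of its action to the universal cover $\wt{\Omega}(V)$.
This is a central extension of $\Gamma(V)$ by $\langle \zeta \rangle \cong \Z$.
When $V=L$ we drop $V$ from the notation.

Let $\Sigma$ be a closed oriented surface and $\phi : \pi_{1}(\Sigma) \to \Gamma$ a homomorphism.
The associated flat bundle with fiber $L \otimes \R$ has an oriented subbundle of positive-definite planes, unique up to homotopy.
We write $e(\phi) \in \Z$ for its Euler number.
The following is Milnor's formula~\cite{Mi58} in our setting.

\begin{lem}
\label{lem: Euler number}
Let $a_{i}, b_{i} \in \wt{\Gamma}$ be lifts of the images under $\phi$ of standard generators of $\pi_{1}(\Sigma)$, and write $\prod_{i}[a_{i},b_{i}] = \zeta^{k}$.
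Then $e(\phi) = \pm k$.
\end{lem}

\begin{proof}
The flat bundle with fiber $\Omega$ is fiber homotopy equivalent to the circle bundle of the plane bundle.
Thus $e(\phi)$ is the obstruction in $H^{2}(\Sigma;\pi_{1}(\Omega))$ to a section of it.
The lifts $a_{i},b_{i}$ specify a section over the $1$-skeleton up to homotopy.
Up to sign, its restriction to the boundary of the $2$-cell represents $\prod_{i}[a_{i},b_{i}] \in \pi_{1}(\Omega)$.
\end{proof}

Denote by $\wt{\Sp}(2g,\Z)$ the preimage of $\Sp(2g,\Z)$ in the universal cover of $\Sp(2g,\R)$.
It is finitely generated and contains $\pi_{1}(\Sp(2g,\R)) = \Z$.

\begin{theo}[Deligne~\cite{De78}]
\label{theo: Deligne}
For $g \geq 2$, every finite-index subgroup of $\wt{\Sp}(2g,\Z)$ contains $2\Z \subset \pi_{1}(\Sp(2g,\R))$.
\end{theo}

\begin{lem}
\label{lem: Deligne subgroup}
There is a finitely generated subgroup $D \subset \wt{\Gamma}$ containing $\zeta$ such that $\zeta^{2} \in \Res(D)$.
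Moreover, $\zeta^{2}$ is a product of commutators of elements of $D$.
\end{lem}

\begin{proof}
Equip $\Lambda^{2}\Z^{4}$ with the wedge pairing, normalized by $e_{1} \wedge e_{2} \wedge e_{3} \wedge e_{4} = 1$.
The group $\Sp(4,\Z)$ fixes $e_{1} \wedge e_{2} + e_{3} \wedge e_{4}$, and so it acts on the orthogonal complement
\[
L_{0} \cong U \oplus U \oplus \langle -2 \rangle.
\]
Embed $L_{0}$ into $L$ using a root of $-E_{8}$.
The discriminant group of $L_{0}$ is $\Z/2$, so every isometry of $L_{0}$ extends to $L$ by the identity on $L_{0}^{\perp}$.
Thus the connected group $\Sp(4,\R)$ acts on $L \otimes \R$ and on $\Omega$, and $\Sp(4,\Z)$ acts through $\Gamma$.
Lifting the action to universal covers gives a homomorphism $\wt{\Sp}(4,\Z) \to \wt{\Gamma}$.
Let $D$ be its image.

The group $\pi_{1}(\Sp(4,\R))$ is generated by the loop of rotations of the $(e_{1},e_{2})$-plane.
The vector
\[
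\omega = (e_{1}+ie_{2}) \wedge (e_{3}+ie_{4}) \in L_{0} \otimes \C
\]
satisfies $\omega \cdot \omega=0$ and $\omega \cdot \bar{\omega}=4$, so $\omega$ or $\bar{\omega}$ lies in $\Omega$.
The rotation by $t$ multiplies it by $e^{\pm it}$.
Hence the generator of $\pi_{1}(\Sp(4,\R))$ maps to $\zeta^{\pm 1}$, and Theorem~\ref{theo: Deligne} gives $\zeta^{2} \in \Res(D)$.

The abelianization of $D$ is finitely generated, hence residually finite.
Therefore $\zeta^{2}$ vanishes in it.
\end{proof}

\subsection{The Milnor fiber and its period map}
\label{subsection: period}

Let $S \cong \C^{11}$ be the space of pairs $s=(g,h)$ of polynomials
\[
g(z) = \sum_{i=0}^{4} g_{i}z^{i}, \qquad h(z) = z^{7} + \sum_{i=0}^{5} h_{i}z^{i}.
\]
For $s \in S$, set
\[
Z_{s} = \{ (x,y,z) \in \C^{3} \mid y^{2} = x^{3} + g(z)x + h(z) \}, \qquad \omega_{s} = \frac{dx \wedge dz}{y}.
\]
Let $\Delta \subset S$ be the hypersurface of those $s$ for which $Z_{s}$ is singular.
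We let $\C^{\ast}$ act on $(x,y,z)$ with weights $(14,21,6)$, on $g_{i}$ with weight $28-6i$, and on $h_{i}$ with weight $42-6i$.
This action preserves the family.
All weights on $S$ are positive, and $\omega_{s}$ has weight $-1$.

The function $\nu = |x|^{6}+|y|^{4}+|z|^{14}$ is weighted homogeneous, and $Z_{0}$ meets $\{\nu=1\}$ transversely.
Choose a weighted ball $B \subset S$ about the origin so small that, for all $s \in B$, the surface $Z_{s}$ is smooth along $\{\nu=1\}$ and transverse to it.
By homogeneity the same holds along $\{\nu = r\}$ for all $r \geq 1$.
Thus $Z_{s}$ is the union of
\[
M_{s} = Z_{s} \cap \{\nu \leq 1\}
\]
and an open collar.
Fix a base point in $B \setminus \Delta$, and take the fiber over it as our model of $M$.

The manifolds $M_{s}$ form a smooth bundle over $B \setminus \Delta$.
Their boundaries form a bundle over the whole contractible space $B$, which we trivialize.
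Since the inclusion $B \setminus \Delta \to S \setminus \Delta$ is a homotopy equivalence, we obtain the monodromy homomorphism
\begin{align}
\label{eq: monodromy}
\mu : \pi_{1}(S \setminus \Delta) \to \pi_{0}(\Diff(M,\del)).
\end{align}
Here $\Diff(M,\del)$ is the group of diffeomorphisms which are the identity near $\del M$.

Suppose that $Z_{s}$ has exactly one singular point, and that it is a node.
We call the boundary of a small disk centered at $s$ in the $h_{0}$-direction a \emph{Lefschetz loop}.
By Picard--Lefschetz theory, its monodromy is the Dehn--Seidel twist in the vanishing sphere.
The square of this twist is smoothly isotopic to the identity, by an isotopy supported near the sphere (see \cite[Section~1]{Se08}).
Consequently:

\begin{lem}
\label{lem: square}
The homomorphism $\mu$ kills every loop which is freely homotopic to a Lefschetz loop traversed twice.
\end{lem}

A \emph{marking} of a smooth fiber $Z_{s}$ is an isometry $H^{2}(Z_{s};\Z) \to L$.
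The \emph{period} of a marked fiber is the image of $[\omega_{s}]$ in $L \otimes \C$.
It lies in the set \eqref{eq: cone}, and we call the marking \emph{positive} if the period lies in $\Omega$.
Positively marked smooth fibers form a principal $\Gamma$-bundle $\widehat{S} \to S \setminus \Delta$.
We fix a positive marking of $M$.

A \emph{root} is a vector $r \in L$ with $r \cdot r=-2$, and its \emph{mirror} is the hypersurface $\{\omega \in \Omega \mid \omega \cdot r = 0\}$.
The mirrors form a locally finite family, and we denote the complement of their union by $\Omega^{\circ}$.
A \emph{meridian} is the boundary of a small holomorphic disk transverse to a mirror at a point which lies on no other mirror.

\begin{theo}[Brieskorn~\cite{Br81}, Looijenga~\cite{Lo84}; see also \cite{HU22}]
\label{theo: period}
\leavevmode
\begin{enumerate}
\item The period defines a $\Gamma$-equivariant biholomorphism $\widehat{S} \to \Omega^{\circ}$.
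\item The resulting covering map $\Omega^{\circ} \to S \setminus \Delta$ sends every meridian to a loop which is freely homotopic to a Lefschetz loop traversed twice.
\end{enumerate}
\end{theo}

The references use somewhat different language, so we include a proof in Section~\ref{section: Appendix}.

\subsection{The families Bauer--Furuta invariant and the Euler class}
\label{subsection: BF}

Let $X$ be a closed oriented smooth $4$-manifold with $b_{1}(X)=0$.
Let $X \to E \to \Sigma$ be a smooth oriented fiber bundle over a closed connected manifold.
We write $H^{+}(E) \to \Sigma$ for a maximal positive-definite subbundle of the flat bundle with fiber $H^{2}(X;\R)$.

The constraint in \cite{KT22} allows the fibers to have boundary, but it has $\Z/2$-coefficients.
We must distinguish all powers of $\zeta$, so we work in a closed manifold containing $M$, where the same comparison of Euler classes is available over $\Z$.
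We recall the argument.

\begin{theo}[{Baraglia~\cite[Theorem~1.1]{Ba21}}]
\label{theo: constraint}
Suppose that the vertical tangent bundle of $E$ has a spin$^{c}$ structure, whose first Chern class restricts to $c \in H^{2}(X;\Z)$ on a fiber.
If $H^{+}(E)$ is oriented and its Euler class in $H^{b^{+}(X)}(\Sigma;\Z)$ is non-zero, then $c^{2} \leq \sigma(X)$.
\end{theo}

\begin{proof}
A finite-dimensional approximation of the Seiberg--Witten equations \cite{BF04,BK22} is a fiberwise $S^{1}$-equivariant pointed map
\[
f : (V_{0} \oplus U_{0})^{+} \to (V_{1} \oplus U_{1})^{+}
\]
between fiberwise one-point compactifications of vector bundles over $\Sigma$.
The $V_{i}$ are complex bundles with the scalar action, and
\[
\rank_{\C}V_{0} - \rank_{\C}V_{1} = \frac{c^{2}-\sigma(X)}{8}.
\]
The $U_{i}$ are real bundles with the trivial action.
On fixed-point sets, $f$ is induced by a linear injection $U_{0} \to U_{1}$ with cokernel $H^{+}(E)$.
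After stabilizing, we may assume that $U_{0}$ is oriented, and then so is $U_{1}$.

The pull-back under $f$ of the equivariant Thom class of the target is $\theta$ times that of the source, for some $\theta \in H^{\ast}_{S^{1}}(\Sigma;\Z) = H^{\ast}(\Sigma;\Z)[u]$.
Restricting to the fixed-point sets and cancelling the Thom class of $U_{0}$, we get
\[
\theta \cdot e_{S^{1}}(V_{0}) = \pm\, e(H^{+}(E)) \cdot e_{S^{1}}(V_{1}).
\]
Each $e_{S^{1}}(V_{i})$ is a monic polynomial in $u$ of degree $\rank_{\C}V_{i}$.
If $e(H^{+}(E)) \neq 0$, the right-hand side is non-zero and has degree $\rank_{\C}V_{1}$ in $u$.
Then $\theta \neq 0$, and the left-hand side has degree at least $\rank_{\C}V_{0}$.
\end{proof}

\section{Proof of the main theorem}
\label{section: Proof}

We first use the period map to show that the relations of $\wt{\Gamma}$ hold among diffeomorphisms up to isotopy.
We then use Theorem~\ref{theo: constraint} to show that there are no further relations.

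\subsection{Construction of the homomorphism}

\begin{prop}
\label{prop: rho}
There is a homomorphism
\[
\rho : \wt{\Gamma} \to \pi_{0}(\Diff(M,\del))
\]
such that the induced action on $H^{2}(M;\Z) = L$ is the projection $\wt{\Gamma} \to \Gamma$.
\end{prop}

\begin{proof}
Let $\wt{\Omega}^{\circ}$ be the preimage of $\Omega^{\circ}$ in $\wt{\Omega}$.
It is the complement of a locally finite union of complex hypersurfaces in a simply-connected complex manifold.
Hence it is connected, and its fundamental group is normally generated by lifts of meridians.

By Theorem~\ref{theo: period}~(1), the composite $\wt{\Omega}^{\circ} \to \Omega^{\circ} \to S \setminus \Delta$ is a regular covering with group $\wt{\Gamma}$.
So we have an exact sequence
\[
1 \to \pi_{1}(\wt{\Omega}^{\circ}) \to \pi_{1}(S \setminus \Delta) \to \wt{\Gamma} \to 1.
\]
By Theorem~\ref{theo: period}~(2) and Lemma~\ref{lem: square}, the monodromy \eqref{eq: monodromy} vanishes on $\pi_{1}(\wt{\Omega}^{\circ})$.
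It therefore descends to a homomorphism $\rho$ on $\wt{\Gamma}$.

The composite $\pi_{1}(S \setminus \Delta) \to \wt{\Gamma} \to \Gamma$ is the monodromy of the bundle of markings $\widehat{S}$.
This is the monodromy action on $H^{2}(M;\Z)$, which proves the last assertion.
\end{proof}

\begin{rem}
\label{rem: Dehn twist}
Since $\omega_{s}$ has weight $-1$, the element $\zeta^{\pm1}$ is represented by an orbit of $S^{1} \subset \C^{\ast}$ in $B \setminus \Delta$.
The circle action trivializes the bundle over this orbit.
On the boundary, this trivialization differs from the one extending over $B$ by the loop of Seifert rotations of $\Sigma(2,3,7)$.
Thus $\rho(\zeta)$ is the boundary Dehn twist or its inverse.
We shall not use this description.
\end{rem}

\subsection{Proof of Theorem~\ref{theo: main}}

Let $M \subset X$ be as in Theorem~\ref{theo: main}.
Since $\del M$ is an integral homology sphere, there is an orthogonal decomposition
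\[
H^{2}(X;\Z) = L \oplus \Lambda,
\]
where $\Lambda$ is the intersection form of the complement of $M$.
The lattice $\Lambda$ is unimodular, and it is negative definite because $b^{+}(X)=2$.
We regard $\Gamma$ as a subgroup of $\Aut(H^{2}(X;\Z))$ acting trivially on $\Lambda$.

\begin{prop}
\label{prop: vanishing}
Let $\Sigma$ be a closed oriented surface.
If a homomorphism $\phi : \pi_{1}(\Sigma) \to \Gamma$ lifts to a homomorphism $\pi_{1}(\Sigma) \to \pi_{0}(\Diff(X))$, then $e(\phi)=0$.
\end{prop}

\begin{proof}
Choose diffeomorphisms representing the images of standard generators of $\pi_{1}(\Sigma)$.
They define a smooth $X$-bundle over the complement of a disk in $\Sigma$.
Its monodromy along the boundary is smoothly isotopic to the identity, so it extends to a smooth bundle $E \to \Sigma$.
We may choose $H^{+}(E)$ inside the flat subbundle with fiber $L \otimes \R$.
Thus $H^{+}(E)$ is oriented and has Euler number $e(\phi)$.

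By Elkies~\cite{El95}, the lattice $\Lambda$ has a characteristic vector $c$ with $c^{2} \geq -\rank \Lambda$.
Since $L$ is even, $c$ is characteristic in $H^{2}(X;\Z)$.
It is fixed by $\Gamma$, and $\sigma(X) = -8-\rank\Lambda$ gives
\begin{align}
\label{eq: index}
c^{2} - \sigma(X) \geq 8.
\end{align}

As $X$ is simply connected and $\Sigma$ is a surface, the Serre spectral sequence gives an exact sequence
\[
0 \to H^{2}(\Sigma;R) \to H^{2}(E;R) \to H^{2}(X;R)^{\pi_{1}(\Sigma)} \to 0
\]
for $R = \Z$ and $R=\Z/2$.
So $c$ extends to an integral class on $E$.
Its mod $2$ reduction differs from $w_{2}$ of the vertical tangent bundle by a class pulled back from $\Sigma$, and we can remove this difference by changing the extension.
Hence the vertical tangent bundle has a spin$^{c}$ structure whose first Chern class restricts to $c$.
Now Theorem~\ref{theo: constraint} and \eqref{eq: index} imply that $e(\phi)=0$.
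\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo: main}]
Define $\rho_{X}$ by composing $\rho$ with extension by the identity.
By Proposition~\ref{prop: rho}, the action of $\wt{\Gamma}$ on $H^{2}(X;\Z)$ is the projection to $\Gamma$.
Thus $\tau=\rho_{X}(\zeta)$ acts trivially on homology, and the kernel of $\rho_{X}$ is contained in $\langle \zeta \rangle$.

Suppose that $\rho_{X}(\zeta^{N})=1$ for some $N>0$.
By Lemma~\ref{lem: Deligne subgroup}, we can write
\[
\zeta^{2N} = \prod_{i=1}^{m}[a_{i},b_{i}], \qquad a_{i},b_{i} \in \wt{\Gamma}.
\]
Let $\Sigma$ be the surface of genus $m$.
The images of $a_{i},b_{i}$ in $\Gamma$ define a homomorphism $\phi : \pi_{1}(\Sigma) \to \Gamma$, and $e(\phi) = \pm 2N$ by Lemma~\ref{lem: Euler number}.
On the other hand, the elements $\rho_{X}(a_{i}), \rho_{X}(b_{i})$ satisfy the surface relation, so they define a lift of $\phi$ to $\pi_{0}(\Diff(X))$.
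This contradicts Proposition~\ref{prop: vanishing}.
Hence $\rho_{X}$ is injective, and $\tau$ has infinite order.

Finally, let $G \subset \pi_{0}(\Diff(X))$ be a subgroup of finite index.
Then $D \cap \rho_{X}^{-1}(G)$ has finite index in $D$, so it contains $\zeta^{2}$ by Lemma~\ref{lem: Deligne subgroup}.
Therefore $\tau^{2} \in G$.
\end{proof}

\section{Applications}
\label{section: Applications}

We now apply Theorem~\ref{theo: main} to the manifolds $X_{n}$.

\subsection{An embedding of the Milnor fiber}

We refer to \cite{GS99} for the handle calculus and the facts on Lefschetz fibrations used in this subsection.

\begin{prop}
\label{prop: embedding}
There is an orientation-preserving smooth embedding of $M$ into $X_{11}$, and hence into $X_{n}$ for all $n \geq 11$.
\end{prop}

\begin{proof}
\emph{Step 1: a handle decomposition.}
The smooth surface $y^{2} = x^{3}-3x+z^{7}$ is one of the $Z_{s}$, so it contains a copy of $M$.
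Its projection to $z$ is obtained by the base change $w=z^{7}$ from the family $y^{2} = x^{3}-3x+w$.
The latter has two nodal fibers, at $w=\pm2$, whose vanishing cycles $a,b$ meet once.
The seventh roots of $2$ and of $-2$ alternate around a circle.
So our surface is the interior of a Lefschetz fibration $W \to D^{2}$ whose fiber is a one-holed torus $F$ and whose sequence of vanishing cycles is $(ab)^{7}$.
It suffices to embed $W$.

Replacing $bab$ by $aba$ is a composition of Hurwitz moves, and it turns $abab$ into $a^{2}ba$.
Therefore
\[
(ab)^{7} \sim (a^{2}ba)^{3}ab = a^{2}\,b\,a^{3}\,b\,a^{3}\,b\,a^{2}\,b \sim a^{10}\,c_{1}c_{2}c_{3}\,b.
\]
Here $c_{1},c_{2},c_{3}$ are the images of $b$ under $8$, $5$ and $2$ Dehn twists along $a$, all of the same sign.
The manifold $W$ is obtained from $F \times D^{2}$ by attaching $2$-handles along these fourteen curves, in successive fibers over $\del D^{2}$, with framing $-1$ relative to the fiber.

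Let $W' \subset W$ be obtained by omitting the last handle.
Let $N$ be obtained from $W'$ by replacing the ten handles along $a$ with a single handle along $a$ with framing $0$ relative to the fiber.
Take ten parallel copies of the core of this handle, and blow up one point on each.
Neighborhoods of the resulting disks are ten handles with framing $-1$.
Thus
\begin{align}
\label{eq: W prime}
W' \subset N \# 10\CPb.
\end{align}

\emph{Step 2: $N$ embeds into $\CP$.}
Attaching a $3$-dimensional $2$-handle to $F \times [0,1]$ along $a \times \{0\}$ gives a solid torus $T$ with meridian $a$ and longitude $b$.
So the union of $F \times D^{2}$ and the $0$-framed handle is $T \times [0,1] \cong S^{1} \times D^{3}$.
The curves $c_{1},c_{2},c_{3}$ lie on concentric tori in $T \times \{1\}$, in this order from the inside.
The curve $c_{i}$ runs once along the longitude and $k_{i}$ times along the meridian, where
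\[
k_{1}-k_{2} = k_{2}-k_{3} = 3\epsilon, \qquad \epsilon \in \{\pm1\}.
\]
When $T$ is placed in $S^{3}$ in the standard way, $c_{i}$ has framing $k_{i}-1$, and $c_{i}$ links $c_{j}$ exactly $k_{j}$ times for $i<j$.
The group $H_{2}(N)$ is generated by the differences of the three handles, and
\begin{align}
\label{eq: squares}
(c_{i}-c_{j})^{2} = k_{i}-k_{j}-2 = 3\epsilon(j-i)-2 \qquad (i<j).
\end{align}
If $\epsilon=-1$, this form is negative definite, and \eqref{eq: W prime} gives $b^{+}(W')=0$.
That is impossible, because $b^{+}(W)=2$ and $W$ is obtained from $W'$ by attaching one $2$-handle.
So $\epsilon=1$.

In $S^{1} \times S^{2} = \del(S^{1} \times D^{3})$, the curves $c_{i}$ are the graphs of three maps $S^{1} \to S^{2}$ with distinct values at each point.
There is a loop of M\"obius transformations which makes these three maps constant.
It defines a diffeomorphism of $S^{1} \times S^{2}$ which extends over $S^{1} \times D^{3}$.
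Hence $N$ is obtained from $S^{1} \times D^{3}$ by attaching handles along three circles $S^{1} \times \{p_{i}\}$, with some framings $n_{i}$.
Since $(c_{i}-c_{j})^{2} = n_{i}+n_{j}$, the formula \eqref{eq: squares} gives
\[
(n_{1},n_{2},n_{3}) = (2,-1,2).
\]
Cancelling the $1$-handle against the $(-1)$-framed handle leaves a Hopf link with framings $(1,1)$.
A handle slide turns it into an unlink with framings $(1,0)$.
Thus $N \cong \CP \# (S^{2} \times D^{2})$, which embeds into $\CP$.

\emph{Step 3: the last handle.}
By Step~2 and \eqref{eq: W prime}, $W'$ embeds into $R = \CP \# 10\CPb$.
Push the attaching circle of the last handle of $W$ slightly into $R \setminus W'$.
Perform surgery on $R$ along this circle, using the framing given by the framing of the handle and the normal direction of $\del W'$.
The resulting manifold contains $W$.
Since $R$ is simply connected, this manifold is $R \# (S^{2} \times S^{2})$ or $R \# \CP \# \CPb$, and both are diffeomorphic to $X_{11}$.
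For $n>11$ we blow up points outside $M$.
\end{proof}

Theorem~\ref{theo: main} and Proposition~\ref{prop: embedding} prove the first assertion of Theorem~\ref{theo: standard}.
They also show that $\rho$ is injective, so $\pi_{0}(\Diff(M,\del))$ is not residually finite either.

\subsection{The intersection of the finite-index subgroups}

To prove the second assertion of Theorem~\ref{theo: standard}, we show that the conjugates of $\tau^{2}$ span a group of infinite rank.
We use Ruberman's $1$-parameter Seiberg--Witten invariants \cite{Ru98,Ru01}.
When $b^{+}=2$ they have to be corrected by a winding number, as in \cite{Ba23,BT}.
We set them up in a way adapted to the central extension.

Fix $n \geq 11$, and put $X=X_{n}$ and $H = H^{2}(X;\Z)$.
With the embedding above, $H = L \oplus \Lambda$, where $\Lambda$ has an orthogonal basis $v_{1}, \ldots, v_{n-10}$ with $v_{i}^{2}=-1$.
Let $\mathcal{C} \subset H$ be the set of characteristic vectors of square $10-n$.
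It contains
\[
c_{0} = v_{1}+\cdots+v_{n-10}.
\]
For the spin$^{c}$ structure given by $c \in \mathcal{C}$, the Dirac operator has complex index $1$, and the Seiberg--Witten moduli space has expected dimension $-1$.

Consider pairs $(g,\eta)$ of a Riemannian metric and a self-dual perturbation.
Let $P_{g} \in \Gr(H)$ be the plane of self-dual harmonic forms.
Let $w_{c}(g,\eta) \in P_{g}$ be the self-dual harmonic part of $2\pi c - \eta$, with the sign of $\eta$ chosen so that reducible solutions exist exactly when $w_{c}(g,\eta)=0$.
Denote by $\Pi_{c}$ the space of pairs with $w_{c}(g,\eta) \neq 0$.
The map
\begin{align}
\label{eq: parameter to cone}
\Pi_{c} \to \Omega(H), \qquad (g,\eta) \mapsto (P_{g}, w_{c}(g,\eta))
\end{align}
is a homotopy equivalence, and it is equivariant under diffeomorphisms fixing $c$.

Call a point of $\Pi_{c}$ \emph{regular} if the equations have no solution there.
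A generic point is regular.
For a generic path $\gamma$ in $\Pi_{c}$ between regular points, let $\#(\gamma) \in \Z$ be the signed count of solutions over $\gamma$, with signs determined by our orientation of positive-definite planes.
We use the following known facts.
\begin{itemize}
\item The number $\#(\gamma)$ depends only on the homotopy class of $\gamma$ in $\Pi_{c}$ relative to its endpoints.
It is additive under concatenation, and it is natural under diffeomorphisms acting on $H$ through $\Gamma(H)$ \cite{Ru98,Ru01}.
\item If $\gamma$ is a loop generating $\pi_{1}(\Pi_{c}) \cong \Z$, then $\#(\gamma) = \pm1$.
This is the wall-crossing formula for families \cite{LL01,BK22} in the case of Dirac index $1$.
\end{itemize}

Let $G_{c} \subset \pi_{0}(\Diff(X))$ be the subgroup of classes which fix $c$ and act on $H$ through $\Gamma(H)$.
We define a homomorphism
\[
\psi_{c} : G_{c} \to \wt{\Gamma}(H)
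\]
lifting the action on $H$.
By the first fact, there is an integer-valued function $\kappa$ on the regular points of the universal cover $\wt{\Pi}_{c}$, unique up to a constant, whose change along any path is the count $\#$.
Let $f$ represent an element of $G_{c}$.
Any lift of $f_{\ast}$ to $\wt{\Pi}_{c}$ changes $\kappa$ by a constant.
By the second fact, exactly one lift preserves $\kappa$.
Through \eqref{eq: parameter to cone}, it determines a lift of $f_{\ast}$ to $\wt{\Omega}(H)$, and we let $\psi_{c}(f)$ be this lift.

The assignment is multiplicative by uniqueness.
To see that it depends only on the isotopy class, let $f_{t}$ be an isotopy and $p$ a regular point.
The path $(f_{t})_{\ast}p$ consists of regular points, so its count is zero, and its image in $\Omega(H)$ is constant.
Hence $\psi_{c}(f_{0})=\psi_{c}(f_{1})$.

Let $\mathcal{T} \subset \pi_{0}(\Diff(X))$ be the kernel of the action on $H$.
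We define homomorphisms $s_{c} : \mathcal{T} \to \Z$ by $\psi_{c}(f) = \zeta^{s_{c}(f)}$.
If a mapping class $h$ acts on $H$ through $\Gamma(H)$, naturality gives
\begin{align}
\label{eq: naturality}
s_{h_{\ast}c}(hfh^{-1}) = s_{c}(f).
\end{align}

\begin{lem}
\label{lem: finite support}
For each $f \in \mathcal{T}$, we have $s_{c}(f)=0$ for all but finitely many $c \in \mathcal{C}$.
\end{lem}

\begin{proof}
Choose a path of metrics $g_{t}$ from $g_{0}$ to $f_{\ast}g_{0}$.
If the equations for $c$ have a solution at some $(g_{t},0)$, the standard a priori estimate bounds the projection of $c$ to $P_{g_{t}}$, uniformly in $c$ and $t$.
Since $c^{2}$ is fixed, this happens for only finitely many $c \in \mathcal{C}$.

For all other $c$, the path $(g_{t},0)$ consists of regular points of $\Pi_{c}$.
Then $\psi_{c}(f)$ is the class in $\pi_{1}(\Omega(H))$ of the loop $(P_{g_{t}}, w_{c}(g_{t},0))$, and $w_{c}(g_{t},0)$ is the projection of $2\pi c$ to $P_{g_{t}}$.
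The loop $P_{g_{t}}$ bounds a singular disk in $\Gr(H)$.
By compactness, only finitely many $c \in \mathcal{C}$ are orthogonal to a plane in this disk.
For the remaining $c$, projecting $2\pi c$ to the planes of the disk contracts the loop in $\Omega(H)$.
\end{proof}

\begin{lem}
\label{lem: value}
We have $s_{c_{0}}(\tau^{2}) = 2$.
\end{lem}

\begin{proof}
The inclusion $\Omega(L) \subset \Omega(H)$ is a $\Gamma$-equivariant homotopy equivalence.
So it induces a homomorphism $\iota : \wt{\Gamma} \to \wt{\Gamma}(H)$ with $\iota(\zeta)=\zeta$.
The image of $\rho_{X}$ lies in $G_{c_{0}}$, and the homomorphisms $\psi_{c_{0}} \circ \rho_{X}$ and $\iota$ agree modulo the central subgroup $\langle \zeta \rangle$.
Hence they agree on commutators.
By Lemma~\ref{lem: Deligne subgroup} they agree on $\zeta^{2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo: standard}]
Put $\Res = \Res(\pi_{0}(\Diff(X)))$.
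This is a normal subgroup, and it contains $\tau^{2}$.
It is contained in $\mathcal{T}$, because $\Aut(H)$ is residually finite.
By Lemma~\ref{lem: finite support}, we obtain a homomorphism
\[
s = (s_{c})_{c \in \mathcal{C}} : \Res \to \bigoplus_{c \in \mathcal{C}} \Z.
\]

Let $\ell \in L$ be a non-zero vector with $\ell^{2}=0$.
For $k \in \Z$, the vector $v_{1}+k\ell$ has square $-1$.
The reflection in it belongs to $\Gamma(H)$ and sends $c_{0}$ to $c_{0}-2v_{1}-2k\ell$.
Since $X$ is the connected sum of $S^{2} \times S^{2}$ and an indefinite simply-connected manifold, Wall's theorem~\cite{Wa64} realizes every isometry of $H$ by a diffeomorphism.
Let $h_{k}$ realize this reflection.
By \eqref{eq: naturality} and Lemma~\ref{lem: value}, the coordinate of $s(h_{k}\tau^{2}h_{k}^{-1})$ at $c_{0}-2v_{1}-2k\ell$ is $2$.

Thus the image of $s$ is not supported on any finite subset of $\mathcal{C}$, and so it is not finitely generated.
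As a subgroup of a countable free abelian group, it is free abelian of countably infinite rank.
\end{proof}

\subsection{Comparison with the topological mapping class group}

Since $\sigma(X_{n}) \neq 0$, every homeomorphism of $X_{n}$ preserves the orientation.
By \cite{Fr82,Pe86,Qu86,GGHKP}, the action on cohomology gives an isomorphism
\[
\pi_{0}(\Homeo(X_{n})) \cong \Aut(H^{2}(X_{n};\Z)).
\]
The map from $\pi_{0}(\Diff(X_{n}))$ to this group is surjective by \cite{Wa64}.

\begin{proof}[Proof of Corollary~\ref{cor: comparison}]
(1) The class $\tau^{2}$ has infinite order.
It acts trivially on homology, so it is topologically trivial.
Under a homomorphism to $GL(d,K)$, the group $\rho_{X}(D)$ maps onto a finitely generated linear group, which is residually finite by Mal'cev's theorem.
Since $\zeta^{2} \in \Res(D)$, the image of $\tau^{2}$ is trivial.

(2) By Lemmas~\ref{lem: Euler number} and \ref{lem: Deligne subgroup}, there is a homomorphism $\phi : \pi_{1}(\Sigma) \to \Gamma$ with $e(\phi) = \pm 2$.
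Let $\Gamma' \subset \Aut(H^{2}(X_{n};\Z))$ be a subgroup of finite index.
The subgroup $\phi^{-1}(\Gamma')$ corresponds to a finite cover of $\Sigma$, and the restriction of $\phi$ to it still has non-zero Euler number.
A splitting over $\Gamma'$ would lift this restriction to $\pi_{0}(\Diff(X_{n}))$, contrary to Proposition~\ref{prop: vanishing}.
\end{proof}

\section{Appendix}
\label{section: Appendix}

We deduce Theorem~\ref{theo: period} from standard results on $K3$ surfaces: the global Torelli theorem, the surjectivity of the period map, and the description of elliptic fibrations in terms of the Picard lattice.
These can be found in \cite{Hu16}.
Nothing in this section is new.

An elliptic $K3$ surface with a section has a Weierstrass equation $y^{2}=x^{3}+g(z)x+h(z)$ with $\deg g \leq 8$ and $\deg h \leq 12$.
The fiber at $z=\infty$ has type $II^{\ast}$ exactly when $\deg g \leq 4$ and $\deg h=7$.
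The other fibers are all irreducible exactly when the affine surface is smooth.
Thus, for $s \notin \Delta$, the surface $Z_{s}$ is the complement in a $K3$ surface $K_{s}$ of ten rational curves, namely the section and the components of the $II^{\ast}$ fiber.
The form $\omega_{s}$ extends to a holomorphic $2$-form on $K_{s}$.

The ten curves span a unimodular lattice $Q \cong U \oplus (-E_{8})$, and
\[
H^{2}(K_{s};\Z) = Q \oplus H^{2}(Z_{s};\Z).
\]
Let $A \in Q$ be the class of degree $1$ on each of the ten curves.
Its coefficients along the long chain starting at the section are $30, 61, 93, 126, 160, 195, 231, 153, 76$, and the remaining coefficient is $115$.
These are positive, and $Z_{s}$ contains no compact curve.
Hence $A$ is ample by the Nakai criterion.

\begin{proof}[Proof of Theorem~\ref{theo: period}]
(1) The period map is holomorphic and $\Gamma$-equivariant.
If a root $r \in L$ were orthogonal to a period, then $r$ or $-r$ would be effective by the Riemann--Roch theorem, contradicting $A \cdot r=0$.
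So the map takes values in $\Omega^{\circ}$.
Both $\widehat{S}$ and $\Omega^{\circ}$ are complex manifolds of dimension $11$, so it suffices to prove that the map is bijective.

Suppose that two marked fibers $Z_{s}$ and $Z_{s'}$ have the same period.
Together with the identity of $Q$, the markings give an isometry $H^{2}(K_{s};\Z) \to H^{2}(K_{s'};\Z)$ which preserves $A$ and sends $[\omega_{s}]$ to $[\omega_{s'}]$.
By the global Torelli theorem, it is induced by an isomorphism of surfaces.
This isomorphism preserves the ten curves, hence the fibration and the section.
So it has the form
\[
(x,y,z) \mapsto (\lambda^{2}x, \lambda^{3}y, \alpha z+\beta).
\]
The normalization of $h$ forces $\beta=0$ and $\lambda^{6}=\alpha^{7}$, which means that the isomorphism is given by an element of our $\C^{\ast}$.
Since $\omega_{s}$ has weight $-1$, this element is $1$.
Thus $s=s'$ and the markings agree.

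Conversely, let $\omega \in \Omega^{\circ}$.
There is a $K3$ surface $K$ with an isometry $H^{2}(K;\Z) \cong Q \oplus L$ under which $\omega$ is the class of a holomorphic $2$-form.
Its Picard lattice is $Q \oplus (L \cap \omega^{\perp})$.
Let $f$ be a primitive isotropic vector in the summand $U$ of $Q$.
After changing the isometry by $-1$ on $Q$ if necessary, and by reflections in $(-2)$-classes of the Picard lattice, we may assume that $f$ is nef.
These changes fix $\omega$.
Then $f$ is the fiber class of an elliptic fibration with a section.

The reducible fibers are determined by the roots of $(-E_{8}) \oplus (L \cap \omega^{\perp})$, and the second summand has no roots.
So there is exactly one reducible fiber, and it has type $II^{\ast}$.
Hence $K \cong K_{s}$ for some $s \notin \Delta$.
Both $L$ and $H^{2}(Z_{s};\Z)$ map isometrically onto the orthogonal complement of this $-E_{8}$ in $f^{\perp}/\Z f$, where $f^{\perp}$ is taken in $H^{2}(K;\Z)$.
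This gives a marking of $Z_{s}$ whose period is a non-zero multiple of $\omega$.
Using the $\C^{\ast}$-action, we make the period equal to $\omega$.

(2) For generic $h_{1}$, the function $x^{3}-3x+z^{7}+h_{1}z$ has twelve non-degenerate critical points with distinct values.
So there is $s_{0} \in S$ such that the only singularity of $Z_{s_{0}}$ is one node.
Let $s(t)$ be obtained from $s_{0}$ by adding $t$ to $h_{0}$.
After the base change $t=u^{2}$, the family has a simultaneous resolution~\cite{At58}.
Hence the surfaces $K_{s(u^{2})}$ extend to a smooth family of $K3$ surfaces over a small disk.
A positive marking then gives a holomorphic map $u \mapsto \omega(u) \in \Omega$.

Let $r \in L$ be the class of the vanishing cycle.
Up to sign, it is the class of the exceptional curve in the central fiber.
On that fiber $A$ is nef and has degree zero only on the exceptional curve, so $\pm r$ are the only roots of $L$ orthogonal to $\omega(0)$.
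For a node in three variables, the integral of the residue form over the vanishing cycle is asymptotic to a non-zero multiple of $t^{1/2}$, as one sees by rescaling Morse coordinates.
Thus $\omega(u) \cdot r$ has a simple zero at $u=0$.
So the image of a small circle under $u \mapsto \omega(u)$ is a meridian, and it projects to a Lefschetz loop traversed twice.

By Eichler's criterion, $\Gamma$ acts transitively on the roots of $L$.
Each mirror is connected, and it remains connected when its intersections with the other mirrors are removed.
Therefore the images of all meridians in $S \setminus \Delta$ are freely homotopic.
\end{proof}

\end{document}
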